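# It is undecidable whether the Shannon capacity of a graph exceeds its independence number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether the Shannon capacity of a finite graph exceeds a given integer, even when that integer is the independence number. The same holds for the regularized quantum independence number. The proof shows that, after adding one fixed graph, the classical capacity detects the operator satisfiability problems behind the quantum graph parameters.

## 1. Introduction

The Shannon capacity of a graph is $\Theta(G)=\sup_k\alpha(G^{\boxtimes k})^{1/k}$. Replacing $\alpha$ by the quantum independence number $\alpha_q$ gives $\Theta_q(G)\ge\Theta(G)$.

**Previous work.** Laurent and Piovesan [LP] sought computable approximations to quantum graph parameters such as $\alpha_q$ and $\chi_q$, in which $0/1$ variables are replaced by operators. Such one-shot operator problems are now known to be undecidable. Slofstra [Sl] proved this for commuting-operator strategies; see [BMZ] for $\alpha_q$ and a one-shot entanglement-assisted capacity.

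For the asymptotic capacity the question remained open, even without entanglement. Alon and Lubetzky [AL] showed that no fixed number of powers approximates $\Theta$, and raised the decidability of "$\Theta(G)>k$". This is listed as a major open problem in [IRCR]. The negative results of [BD] concern channels specified by real numbers and do not apply to finite graphs.

**Theorem 1.** *No algorithm decides, given a finite graph $G$, whether $\Theta(G)>\alpha(G)$. Hence none decides, given $G$ and an integer $k$, whether $\Theta(G)>k$. Both statements also hold with $\Theta_q$ in place of $\Theta$.*

Since $\Theta(G)>\alpha(G)$ is witnessed by a finite power, two consequences follow at once.

- The least $k$ with $\alpha(G^{\boxtimes k})>\alpha(G)^k$, when it exists, has no computable bound in terms of $|V(G)|$.
- No sound, recursively enumerable system of certificates proves all true equalities $\Theta(G)=\alpha(G)$.

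We do not settle whether $\Theta$ can be approximated to any prescribed precision. We also do not treat the capacity assisted by arbitrary entangled states, for which see [Li].

Theorem 1 follows from a structural result. Call a clique of a graph $X$, possibly empty, *extendable* if it lies in a maximum clique. Let $\mathcal R(X)$ be the ring with one generator for each extendable clique and these relations:

- $b^2=b$;
- $bb'=0$ if every vertex of $b$ is adjacent to every vertex of $b'$;
- $b\cup b'=b+b'$ if, in addition, $b\cup b'$ is extendable;
- all maximum cliques are equal.

The common value $\iota$ of the maximum cliques is the identity of $\mathcal R(X)$.

**Theorem 2.** *There is a fixed graph $H$ with the following property. Let $X$ be a nonempty graph and $G=\overline X\sqcup\overline H$.*

*(a) Suppose a C\*-algebra with a tracial state contains projections $p_x$ of trace $1/\omega(X)$, with $p_xp_y=0$ on the edges of $X$. Then $\alpha(G)=\Theta(G)=\Theta_q(G)$.*

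*(b) If $2\iota=0$ in $\mathcal R(X)$, then $\Theta(G)>\alpha(G)$.*

For example, (a) applies whenever $\chi_q(X)=\omega(X)$.

**Method.** Section 3 turns algebraic identities into triangular systems of vectors. These use one-sided orthogonality, whereas zero-error codes need two-sided orthogonality. Section 4, the main step, shows that finitely many auxiliary graphs convert the first into the second with no loss of rate. Section 5 uses this to simulate arbitrarily long derivations with one fixed $H$.

Part (a) is a tracial form of Haemers' bound [Ha, GGL]. We also borrow Higman's linearization trick, the rank-two representation of the cyclic triangle [CFGLS], and the constant-sum trick familiar from Sperner capacity and tensor degeneration. The codes of Bohman and Holzman [BH] and the matroid tensor products of [BGILPS] suggested the approach.

## 2. Spectral points

From now on, edges join *distinguishable* symbols. Write $X\oplus Y$ for the join. In the product $X\otimes Y$, two pairs are adjacent if they are adjacent in some coordinate. Thus $\Theta(\overline X)=\lim\omega(X^{\otimes n})^{1/n}$.

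We use Strassen duality [St; Zu, §3]. Suppose a commutative semiring has a preorder that respects both operations, restricts to the usual order on $\mathbb N$, and satisfies $a\preceq rb$ for some $r\in\mathbb N$ whenever $b\ne0$. Then for $a\succeq2$,
$$\lim_n\max\{r\in\mathbb N:r\preceq a^n\}^{1/n}=\min_f f(a),$$
where $f$ ranges over the monotone semiring homomorphisms to $\mathbb R_{\ge0}$.

Apply this to graphs, with $X\preceq Y$ meaning $\omega(X\otimes Z)\le\omega(Y\otimes Z)$ for all $Z$. The hypotheses are immediate, and $K_r\preceq X$ iff $r\le\omega(X)$. We call the resulting maps $f$ *spectral points*. They are monotone under graph homomorphisms, satisfy $f\ge\omega$, and
$$\Theta(\overline X)=\min_f f(X)\qquad\text{if }\omega(X)\ge2.\tag{1}$$

Given $f$, call a nonempty graph $X$ *tight* if $f(X)=\omega(X)$. Adding nonadjacent twins of vertices preserves both $f$ and $\omega$.

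The blow-up $X[\mu]$ replaces each vertex $x$ by a clique of size $\mu(x)$.

**Lemma 3.** *For a constant $k$ we have $f(X[k])\ge kf(X)$. Also $f(X[\mu])^n\le f(X^{\otimes n}[\mu^{\otimes n}])$.*

*Proof.* Blowing up cliques gives $X\otimes K_k\preceq X[k]$.

For the second claim, take a clique in $X[\mu]^{\otimes n}\otimes Z$. Independently at each position, choose a uniformly random representative of each blown-up vertex. The members using only representatives form a clique of $X^{\otimes n}\otimes Z$. Its expected $\mu^{\otimes n}$-weight is the size of the original clique. Blowing it up gives $X[\mu]^{\otimes n}\preceq X^{\otimes n}[\mu^{\otimes n}]$. ∎

For idempotent matrices, write $p\to q$ if $qp=0$, and $p\perp q$ if both arrows hold. Note that
$$p\to p'\ \text{ and }\ r'\to r\quad\Longrightarrow\quad p\otimes r\perp p'\otimes r'.\tag{2}$$
For each rational idempotent, fix a decomposition into orthogonal rank-one idempotents, its *pieces*.

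A *gadget* is a finite set of rank-one idempotents in $M_k(\mathbb Q)$ that contains the diagonal matrix units, viewed as a graph with adjacency $\perp$. Its clique number is $k$.

A statement holds *with finitely many gadgets* if there is a finite set of gadgets such that it holds for every $f$ making them tight. The set may depend on data fixed beforehand, but never on the graph $X$ in the statement.

## 3. From algebraic identities to triangular systems

An *event system* $B$ consists of a set of events, a symmetric irreflexive relation $\perp$, and a family of *contexts*. A context is a finite set of pairwise orthogonal events, and every event lies in one.

The unital $\mathbb Q$-algebra $\mathcal A(B)$ is generated by the events, subject to $bb'=0$ for $b\perp b'$ and $\sum_{b\in C}b=1$ for each context $C$. Events are idempotent in $\mathcal A(B)$, and reversal of words is an anti-automorphism. Any identity in $\mathcal A(B)$ already holds in a finite subsystem.

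A *label* is an event or the symbol $1$, which is orthogonal to nothing. Each label has a formal size $|b|$, in the abelian group with relations $\sum_{b\in C}|b|=|1|$.

In a *product* of systems, labels are tuples of labels, and two are orthogonal if they are orthogonal in some coordinate. Contexts are products of contexts, where some but not all factors may be replaced by $\{1\}$. Multiplying by the sum over a full product context shows that a tuple is the sum of the members of that context refining it. So the factors commute, and a tuple is the product of its coordinates.

The system $\mathrm{Mat}_k$ consists of all nonzero idempotents of $M_k(\mathbb Q)$, with the resolutions of the identity as contexts. A *window* in $B$ is a family of events $[p]$, $p\in\mathrm{Mat}_k$, such that every resolution of the identity, together with one fixed set of completing events, is a context.

**Lemma 4** (a Gleason-type lemma). *For a window with $k\ge3$, we have $[p]=h_+(p)+h_-(p)$. Here $h_+:M_k(\mathbb Q)\to\mathcal A(B)$ is a homomorphism, $h_-$ is an anti-homomorphism, and their ranges annihilate each other.*

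*Proof.* The map $p\mapsto[p]$ is additive on orthogonal idempotents. Suppose $\varphi(v)=\psi(u)=1$ and $\varphi(u)=\psi(v)=0$. Two orthogonal decompositions of $v\varphi+u\psi$ give
$$[(v+u)\varphi]-[v\varphi]=[u\psi]-[u(\psi-\varphi)].$$
Fix $\varphi$ and $u$. Two choices $v,v'$ admit a common $\psi$ unless $v-v'\in\mathbb Qu$. In that case compare both with a third choice, using $k\ge3$. So the left side does not depend on $v$, and $[v\varphi]$ is affine in $v$. By symmetry it is affine in $\varphi$.

Thus $\Psi(v,\varphi)=\varphi(v)\,[v\varphi/\varphi(v)]$ is the restriction of a linear function in each variable separately. Expanding $v$ in a basis shows that $\Psi$ agrees with one bilinear map for generic $\varphi$, hence wherever it is defined. So $[\cdot]$ extends linearly to $M_k(\mathbb Q)$.

The identity $[x^2]=[x]^2$ holds for diagonalizable $x$, hence for all $x$ by Zariski density. By Jacobson and Rickart [JR], every Jordan homomorphism on $M_k(\mathbb Q)$, $k\ge2$, has the stated form. ∎

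A *labelled matrix* $N$ is a rational matrix whose rows and columns carry labels. Put $\widehat N_{ij}=N_{ij}b_ib_j\in\mathcal A(B)$. An entry is *void* if its two labels are orthogonal.

A *certificate* for $N$ in $\mathbb Q^e$ consists of:

- a covector $\varphi_i$ for each row and a vector $v_j$ for each column, with $\varphi_i(v_j)=N_{ij}$ on non-void entries;
- two ordered lists $J_-,J_+$ of *fillers*, each a triple $(b,v,\varphi)$ with $b$ a label and $\varphi(v)=1$.

Order these objects with $J_-$ first, then all rows and columns (tied), then $J_+$. We require every covector to kill every strictly earlier vector, unless their labels are orthogonal. The *cost* is $e|1|-\sum_{\text{fillers}}|b|$.

**Lemma 5.** *Suppose $\widehat N$ factors through labels $c_1,\dots,c_s$, meaning that $\widehat N_{ij}=\sum_k\xi_{ik}c_k\zeta_{kj}$ with $\xi_{ik},\zeta_{kj}\in\mathcal A(B)$. Then $N$ has a certificate of cost $\sum_k|c_k|$.*

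*Proof.* **Basic certificates.** Direct sums show that costs add under sums of matrices. A matrix supported on one row with label $b$ has a certificate of cost $|b|$: take $e=1$, and put the other members of a context containing $b$ in $J_-$ (none if $b=1$). The same holds for one column, using $J_+$.

**Moves.** The following moves, and their column versions, preserve the set of achievable costs.

1. Change void entries.
2. Rescale a row, or add to it a multiple of another row that has the same label or the label $1$.
3. Replace a row labelled $1$ by copies labelled by the members of a context $C$.

Only the reverse of move 3 needs an argument. Let the copies have covectors $\varphi_b$ and common entries $n_j$. Add a basis vector $y$ to the space, and replace each column vector $v_j$ by $v_j+n_jy$. Use $y^*$ for the merged row. Put the fillers $(b,y,y^*-\varphi_b)$, $b\in C$, at the start of $J_+$. This is a certificate of the same cost.

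There is also a *pivot rule*. Suppose a row and a column with the same label $b$ meet in a nonzero entry, and the rest of that column or row is zero. Deleting both shifts the set of costs by $-|b|$. In one direction, move the pair to the end of $J_-$ or the start of $J_+$, respectively. In the other, add a basic certificate.

**Networks.** A *network* is a labelled matrix with the rows and columns of $N$, together with an ordered set of *nodes*. Each node is both a row and a column, with one label. The block on the nodes is upper triangular with diagonal $-1$. All other nonzero entries are regarded as edges from their row to their column.

A *net cost* is a cost minus the total size of the nodes. Let $g_{ij}$ be the sum, over paths from row $i$ to column $j$, of the product of the edge entries times the word of node labels. We claim that the set of net costs depends only on the elements $b_ig_{ij}b_j\in\mathcal A(B)$.

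Two nodes with the same label and the same incoming edges can be merged, adding their outgoing edges. To do so, subtract the first column from the second, add the second row to the first, and pivot. The dual merge and the inverse splittings are also allowed. A node with no incoming or no outgoing edge can be deleted by pivoting.

Split nodes in increasing order by incoming edges, then in decreasing order by outgoing edges. This leaves internally disjoint paths. By move 2 and pivoting, nodes labelled $1$ can be inserted or removed. After rescaling, paths with the same ends and the same word can be merged. So only the formal polynomials $g_{ij}$ matter.

By moves 3 and 1, a node labelled $1$ can be replaced by the sum over a context. By move 1, a path with consecutive orthogonal labels can be deleted. So only the class of $g_{ij}$ in $\mathcal A(B)$ matters. Finally, insert a context containing $b_i$ at the start of each path and delete the void branches. Doing the same at the other end replaces $g_{ij}$ by $b_ig_{ij}b_j$. This proves the claim.

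**Conclusion.** Build a network with middle nodes $c_k$, earlier nodes computing $\xi$, and later nodes computing $\zeta$. By the claim, its net costs are the costs of $N$. It is supported on the columns of the earlier and middle nodes and the rows of the middle and later nodes. Basic certificates therefore give net cost $\sum_k|c_k|$. ∎

We apply this to square matrices with unit diagonal and matching row and column labels. Their indices are called *slots*. Each slot or filler $j$ then has an idempotent $P_j=v_j\varphi_j$. If $j$ and $j'$ have non-orthogonal labels, then
$$P_j\to P_{j'}\quad\text{whenever $j$ is strictly earlier than $j'$, or both are slots and }N_{j'j}=0.\tag{3}$$

## 4. Using one-sided orthogonality without loss

A *type* $\tau=(E,K,w)$ consists of a gadget $E\subset M_e(\mathbb Q)$ and positive integers $K,w$. A *clocked graph* of type $\tau$ is a tight graph $X$ with a map $P:V(X)\to E$ and *clocks* $t^1,\dots,t^K:V(X)\to\mathbb Z$. We require $|t^h(x)-t^h(y)|\le w$ for nonadjacent $x,y$.

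Define a graph $X^{(n)}$ on $V(X)^n$. Two words $x,y$ are adjacent if either condition holds:

- At some position, $x_i\sim y_i$ or $P(x_i)\perp P(y_i)$.
- For some $h$, the sequences $(t^h(x_i))_i$ and $(t^h(y_i))_i$ differ, and at every position where they differ, the idempotent with the smaller clock value has an arrow to the other.

Let $\lambda(\tau)$ be the supremum, over clocked graphs of type $\tau$, of
$$\limsup_n\frac{f(X^{(n)})^{1/n}}{e\,\omega(X)}.$$
Recording the sequence of idempotents maps $X^{(n)}$ to $(X\otimes K_{|E|})^{\otimes n}$. Hence $\lambda(\tau)\le|E|/e<\infty$.

**Theorem 6.** *Fix $\tau$. With finitely many gadgets, $\lambda(\tau)\le1$.*

We will simulate $m$ symbols by one gadget and only $O(\log^2m)$ symbols of a universal type $\tau_0$. Applied to $\tau_0$ itself, this forces $\lambda(\tau_0)\le1$.

### 4.1. A universal certificate

Take distinct lines $\ell_i\subset\mathbb Q^2$, $i\in\mathbb Z_3$. Let $U_i$ be the idempotent with image $\ell_i$ and kernel $\ell_{i-1}$, so that $U_i\to U_{i+1}$. Any two of the nine idempotents $U_i\otimes U_j$ are joined by an arrow. Those with equal $i+j$ are orthogonal.

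Add one element with $i+j=2$ to the class $i+j=0$, and a different one to the class $i+j=1$. Each resulting set of four can be ordered so that every element has an arrow to all later ones. Write these two lists as $(v^c_a\varphi^c_a)_{a\in[4]}$, where the parity of $c$ selects the list.

The slots are the $d=48$ triples $z=(c,\kappa,a)\in\mathbb Z_4\times\mathbb Z_3\times[4]$. We call $c$ the *colour*. Put
$$\Gamma_\pm(z',z)=\varphi^{c'}_{a'}(v^c_a)\quad\text{if }c'-c\equiv\delta\text{ and }\kappa'-\kappa\equiv\pm\delta\text{ for some }\delta\in\{0,1,-1\},$$
and $\Gamma_\pm(z',z)=0$ otherwise. Let $\Gamma=\Gamma_+$ on pairs of equal colour, and $\Gamma=\Gamma_++\Gamma_-$ on the other pairs.

Let $M(z',z)=1$ if the colours are equal, or $\Gamma_+(z',z)\ne0$, or $\Gamma_-(z,z')\ne0$. Let $M(z',z)=0$ otherwise. For different colours, at most one of the four numbers $\Gamma_\pm(z',z)$, $\Gamma_\pm(z,z')$ is nonzero. Hence for all pairs,
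$$M(z',z)\,\Gamma(z',z)=\Gamma_+(z',z),\qquad M(z,z')\,\Gamma(z',z)=\Gamma_-(z',z).\tag{4}$$
Let $M_z$ be row $z$ of $M$, and put $r_z=e_zM_z\in M_d(\mathbb Q)$. This is a rank-one idempotent, and $r_z\to r_{z'}$ iff $M(z',z)=0$.

We need two more event systems. The events of $\mathrm{Ctrl}$ are the nonempty subsets of $\mathbb Z_4$. Disjoint sets are orthogonal, and partitions are contexts.

The events of $\mathrm{Cyc}$ are the pairs $(\kappa,p)\in\mathbb Z_3\times\mathrm{Mat}_3$, with
$$(\kappa,p)\perp(\kappa,p')\iff p\perp p',\qquad(\kappa,p)\perp(\kappa+1,p')\iff p\perp e_{33}\ \text{ or }\ p'\perp e_{11}.\tag{5}$$
The six events $s_\kappa=(\kappa,e_{11})$ and $s'_\kappa=(\kappa,e_{22})$ form a context. The other contexts make each $\{\kappa\}\times\mathrm{Mat}_3$ a window, completed by $s'_{\kappa+1},s_{\kappa+2},s'_{\kappa+2}$. Comparing contexts gives $(\kappa,e_{33})=s_{\kappa+1}$ in the algebra.

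Put $u_\kappa=(\kappa,\frac12(e_1+e_3)(e_1+e_3)^T)$. Inserting the six-event context gives $u_\kappa u_{\kappa+1}=u_\kappa s_{\kappa+1}u_{\kappa+1}$, and the reversed identity. For $s\in\{s_\kappa,s_{\kappa+1}\}$, Lemma 4 gives $su_\kappa s=s/2$ and $u_\kappa su_\kappa=u_\kappa/2$. Therefore $u_\kappa u_{\kappa'}u_\kappa=u_\kappa/4$ for $\kappa\ne\kappa'$.

Set $\eta_{\kappa\kappa}=u_\kappa$, and $\eta_{\kappa'\kappa}=2u_{\kappa'}u_\kappa$ for $\kappa'\ne\kappa$. Then
$$\eta_{\kappa'\nu}\,u_\nu\,\eta_{\nu\kappa}=\eta_{\kappa'\kappa}\quad\text{if }\kappa=\kappa'\text{ or }\nu\in\{\kappa,\kappa'\}.\tag{6}$$

In $\mathrm{Ctrl}\times\mathrm{Mat}_d\times\mathrm{Cyc}$, give slot $z$ the label $(\{c,c+1\},r_z,u_\kappa)$. Let $N(z',z)$ equal $\Gamma(z',z)$ if $\kappa=\kappa'$, and $2\Gamma(z',z)$ otherwise.

We claim that $\widehat N$ factors through four copies of each label $(1,e_{11},u_\nu)$, $\nu\in\mathbb Z_3$. Apply Lemma 4 to $\mathrm{Mat}_d$, and put
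$$\xi_z^+=h_+(e_ze_1^T),\quad\zeta_z^+=h_+(e_1M_z),\quad\xi_z^-=h_-(e_1M_z),\quad\zeta_z^-=h_-(e_ze_1^T).$$
Write $\sigma_i$ for the event $\{i\}$ of $\mathrm{Ctrl}$. By (4),
$$\widehat N(z',z)=\sum_{i\in\{c,c+1\}\cap\{c',c'+1\}}\ \sum_\pm\sigma_i\,\Gamma_\pm(z',z)\,\xi^\pm_{z'}\zeta^\pm_z\,\eta_{\kappa'\kappa}.$$
For $(\nu,n)\in\mathbb Z_3\times[4]$, take the factors
$$\xi_{z,(\nu,n)}=\sum\sigma_i\,(\varphi_a^c)_n\,\xi_z^\pm\,\eta_{\kappa\nu},\qquad\zeta_{(\nu,n),z}=\sum\sigma_i\,(v_a^c)_n\,\zeta_z^\pm\,\eta_{\nu\kappa}.$$
Both sums run over the pairs $(i,\pm)$ for which $(i,\nu)=(c+1,\kappa)$ or $(i,\nu)=(c,\kappa\mp1)$. In the product, terms with different $i$ or different signs vanish. So (6) proves the claim.

Fix a certificate for $N$ from Lemma 5, in dimension $e_0$. Let $E_0$ be a gadget containing its idempotents.

### 4.2. The universal type

Let $H_3\subset M_3(\mathbb Q)$ be a gadget containing the pieces of all $3\times3$ idempotents in the labels of this certificate. For $L$ divisible by $3$, define the *chain* $C_L$ on $[L]\times H_3$. Vertices $(k,p)$ and $(k',p')$ are adjacent if $|k-k'|\ge2$, and otherwise according to (5).

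The vertices $(k,e_{11})$, $(k,e_{22})$ and $(L,e_{33})$ form a clique of size $2L+1$. The map
$$(k,p)\mapsto e_{33}^{\otimes(k-1)}\otimes p\otimes e_{11}^{\otimes(L-k)}$$
is a homomorphism to $H_3^{\otimes L}$. The $3^L-2L-1$ words of diagonal units outside its image are adjacent to the whole image. So if $H_3$ is tight, then $C_L$ is tight, with value $2L+1$.

The *pieces* of an event $(\kappa,p)$ of $\mathrm{Cyc}$ are the chain vertices $(k,p')$ with $k\equiv\kappa$ and $p'$ a piece of $p$. The pieces of the label $1$ are those of the six-event context. Orthogonal events have completely adjacent pieces, and every context has $2L$ pieces.

A *letter* is a triple $(j,r,y)$. Here $j$ is a slot or filler with label $(\Sigma,p,g)$, $r$ is a piece of $p$, and $y$ is a piece of $g$. A coordinate $1$ is read as $\Sigma=\mathbb Z_4$ or $p=I$. We record two counts.

- There are $4L$ slot letters of each colour, indexed by $(k,a)\in[L]\times[4]$.
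- For each $i\in\mathbb Z_4$, there are $2Lde_0-4L$ filler letters with $i\in\Sigma$. This is the cost formula of Lemma 5, evaluated by counting pieces.

Put $\theta=4L/(2Lde_0)=2/(de_0)\in(0,1)$.

Let $Y_L$ be the graph on all pairs $(j,y)$ with $y\in C_L$, with adjacency inherited from $C_L$, and let $P(j,y)=P_j$. Give it three clocks:

- $t^1$ is the position of $j$ in the certificate, with all slots tied;
- $t^2$ is the coordinate $k$ of $y$;
- $t^3$ is $4c+a$ on slots, with $c\in\{0,1,2,3\}$, and $0$ on fillers.

Then $Y_L$ is a clocked graph whose type $\tau_0$ does not depend on $L$.

**Lemma 7.** *Take two slot letters whose colours are equal or consecutive and whose chain coordinates satisfy $|k-k'|\le1$. Suppose the first has lexicographically smaller $(t^2,t^3)$. Then either $P_z\to P_{z'}$, or the colours differ and the idempotent $r$ of the higher colour has an arrow to that of the lower.*

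Here $c+1$ counts as higher than $c$.

*Proof.* If the labels are orthogonal, then $r_z\perp r_{z'}$, and the second alternative holds. Otherwise, by (3), we may assume $\Gamma(z',z)\ne0$.

Equal colours would force $k=k'$ and $a'\le a$, contrary to the order. So $c'-c=\pm1$ and $k'=k+1$. If $c'=c+1$, then $\Gamma_-(z',z)=0$, and (4) gives $r_{z'}\to r_z$. If $c'=c-1$, then $\Gamma_+(z',z)=0$, and (4) gives $r_z\to r_{z'}$. ∎

### 4.3. Proof of Theorem 6

Let $X$ be clocked of type $\tau=(E,K,w)$, with a maximum clique $S$ of size $s$. Fix $m$ and put $\ell=\lceil\log_2(2mw)\rceil$.

**Registers.** For $x\in V(X)^m$, put $T^h(x)=\sum_it^h(x_i)$. The *digits* of $T^h$ are the top digit $\lfloor T^h/2^\ell\rfloor\in\mathbb Z$ and the $\ell$ lower bits. Allocate one *register* to each top digit and $\ell$ registers to each bit. This makes $R=K(1+\ell^2)$ registers.

In each register, let $c(x)$ be the corresponding digit. Let $\sigma(x)=\lfloor(T^h(x)+mw)/2^\ell\rfloor$ in a top register, and $\sigma(x)=1$ in a bit register. Then
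$$x,x'\text{ equal or nonadjacent in }X^{\otimes m}\quad\Longrightarrow\quad\sigma(x)\in\{c(x'),c(x')+1\}.\tag{7}$$

**Blocks.** A *block* consists of $x\in V(X)^m$, an idempotent $D$, and one letter per register. Each letter is either a slot letter of colour $c(x)\bmod4$, or a filler letter with $\sigma(x)\bmod4\in\Sigma$.

A block is *good* if every digit has a slot letter in at least one of its registers. In a good block, $x$ is arbitrary and $D=\bigotimes_iP(x_i)$. In a bad block, we require $x\in S^m$, and $D$ is any diagonal unit of $M_{e^m}$.

Let $H_{\tau,m}$ be a gadget of dimension $e^md^R$ containing all the products $D\otimes r_1\otimes\dots\otimes r_R$ that can occur. It does not depend on $X$ or $L$. Assume that it and $H_3$ are tight.

A word of $n$ blocks determines a vertex of
$$W=(X^{\otimes m}\otimes H_{\tau,m})^{\otimes n}\otimes\big(Y_L^{(n)}\big)^{\otimes R}.$$
Call two words *directly adjacent* if they are adjacent in an $X$-coordinate, a gadget coordinate, or a chain coordinate. This implies adjacency in $W$.

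The *frame* of a word records the positions of its slot letters, all its filler letters, and the pairs $(x,D)$ of its bad blocks.

**Step 1: words with different frames are adjacent.** Suppose that in some block and register, the two letters have orthogonal labels and at least one is a filler. We claim the words are directly adjacent.

This is clear for orthogonality in $\mathrm{Mat}_d$ or $\mathrm{Cyc}$. Orthogonality in $\mathrm{Ctrl}$ cannot occur in a bit register, since both sets contain $1$. In a top register, the filler makes its block bad, so $x\in S^m$. If the other letter is a slot, (7) gives $x\sim x'$. If it is a filler, then $x'\in S^m$ and $\sigma(x')\ne\sigma(x)$, so again $x\sim x'$.

Now take two words that are not directly adjacent. If their $t^1$-sequences differ in some register, the claim and (3) make them adjacent in that copy of $Y_L^{(n)}$. Otherwise their frames agree, since different pieces of one filler, or different pairs $(x,D)$ in a bad block, would give direct adjacency.

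**Step 2: words with the same frame.** Fix a frame with $g$ good blocks and $q$ slot positions. A word with this frame is determined by its *data* in $V(X)^{mg}$ and a pair $(k,a)$ at each slot position. We show that this defines a homomorphism
$$X^{(mg)}\big[(4L)^q\big]\longrightarrow W.$$

Take two such words that are not directly adjacent. Call a register *aligned* if, at each of its slot positions, the two digits are equal, or they differ by one and $D_{\rm lower}\to D_{\rm higher}$.

In an aligned register, the second alternative of Lemma 7 would give direct adjacency by (2). So there is an arrow in the lexicographic direction of $(t^2,t^3)$ at every slot position where the letters differ. The filler letters agree. If the letters differ anywhere, the words are therefore adjacent in that register: use $t^2$ if its sequences differ, and $t^3$ otherwise.

If the data are equal, all registers are aligned. So distinct words with equal data are adjacent.

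Now suppose the data are adjacent in $X^{(mg)}$. Since the words are not directly adjacent, this is due to some clock $t^h$. A block whose $t^h$-sequences differ but have equal sums would contain arrows in both directions, giving $D\perp D'$. Hence $T^h$ differs in some block. Moreover, $T^h(x)<T^h(x')$ implies $D\to D'$ in every block, and always $|T^h(x)-T^h(x')|\le mw$.

Take the most significant digit of $T^h$ that differs in some block. Wherever it differs, it differs by one, in the same direction as $T^h$. So all its registers are aligned. A block where it differs is good, so one of these registers holds a slot letter there. The words are adjacent in that register.

**Step 3: counting.** Put
$$\pi=\theta^K\big(1-(1-\theta)^\ell\big)^{K\ell}.$$
This is the probability that a block is good when each register independently holds a slot with probability $\theta$. Sum over the frames with $g$ good blocks. Steps 1 and 2, Lemma 3 and the letter counts give
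$$\binom ng\pi^g(1-\pi)^{n-g}(2Lde_0)^{Rn}(se)^{m(n-g)}f(X^{(mg)})\ \le\ f(W)=(se)^{mn}d^{Rn}f(Y_L^{(n)})^R.$$

Take $n=\lceil g/\pi\rceil$ and let $g\to\infty$. The binomial probability is $\exp(-o(n))$. Also $f(X^{(k)})$ is nondecreasing in $k$, by appending a fixed vertex, so restricting to multiples of $m$ does not change the upper limit. Take $n$th roots, let $L\to\infty$, and take the supremum over $X$. We obtain
$$\lambda(\tau)^{m\pi}\le\lambda(\tau_0)^R.\tag{8}$$

As $m\to\infty$, we have $\pi\to\theta^K>0$ and $R=O(\log^2m)$. For $\tau=\tau_0$, fix one $m$ with $m\pi>R$. Since $\lambda(\tau_0)$ is finite, (8) gives $\lambda(\tau_0)\le1$. For general $\tau$, now apply (8) with $m=1$. Only three gadgets were used. ∎

## 5. Simulating long derivations

A *realization* of a system $B$ in $X$ assigns a clique, possibly empty, to each event. Orthogonal events must receive completely adjacent cliques, and the union over each context must be a maximum clique. Formal sizes then become cardinalities, with $|1|=\omega(X)$.

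**Lemma 8** (compression). *Fix a finite system $B$ and a slot matrix $N$ such that $\widehat N$ factors through $c_1,\dots,c_s$. The following holds with finitely many gadgets.*

*Let $B$ be realized in a tight graph $X$. Let $Y$ have vertices $(x,j)$, with $j$ a slot and $x\in b_j$; if $b_j=1$, then $x$ is arbitrary. Join two vertices when $x\sim x'$ or $N_{jj'}=N_{j'j}=0$. Then $f(Y)\le\sum_k|c_k|$.*

*Proof.* Take the certificate of Lemma 5. Let $\widetilde X$ consist of all pairs $(x,j)$ with $j$ a slot or filler. Give it the adjacency of $X$, the idempotents $P_j$, and the position of $j$ as its clock.

Consider the filler pairs with $x\in b_j$, reading the label $1$ as a fixed maximum clique. There are $q=e\,\omega(X)-\sum|c_k|$ of them.

The natural map $(Y\oplus K_q)^{\otimes n}\to\widetilde X^{(n)}$ is a homomorphism. Indeed, take adjacent words with no $X$-adjacent coordinate. Then no coordinate has orthogonal labels. If the clock sequences differ, apply (3). Otherwise the adjacent coordinate consists of two slots, and (3) gives $P_j\perp P_{j'}$.

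Theorem 6 now gives $f(Y)+q\le e\,\omega(X)$. ∎

All polynomials below are noncommutative and have no constant term. Let $B^+$ be $B$ with a new event $\infty$, orthogonal to all others and added to every context. Sending $1$ to $1-\infty$ shows that polynomial identities of $B$ remain valid in $B^+$. Say that $B$ is *present* in $X$ if $B^+$ is realized in $X$.

An *extension* of a tight graph $X$ is a tight graph $X'$ with a homomorphism $X\oplus K_r\to X'$, where $r=\omega(X')-\omega(X)$. We identify cliques of $X$ with their images. Extendable cliques stay extendable. Present systems stay present, by adding $K_r$ to $\infty$.

Present systems $B_1,\dots,B_j$ can be *glued*. Take the disjoint union of the $B_i^+$. Whenever two events $b,b'$ have the same clique, we may add an event $\gamma$ and contexts $\{b,\gamma\},\{b',\gamma\}$, forcing $b=b'$. The glued system is realized. A fixed list of finite systems has only finitely many gluings.

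A *witness* for a polynomial $a$ is a finite system with distinguished events $\beta_i$ satisfying $a(\beta)=0$.

The next lemma replaces a polynomial by a product of four events.

**Lemma 9** (naming). *For each polynomial $a$ there is a finite system $\mathrm{Name}_a$, with events $\bar\beta_i,\varepsilon,p,F,p'$, in which*
$$a(\bar\beta)=\varepsilon\,pFp'\,\varepsilon,\qquad pFp'\in\text{the ideal generated by }a(\bar\beta).$$
*With finitely many gadgets, the following holds. For any extendable cliques $\beta_i$ of a tight graph $X$, the system $\mathrm{Name}_a$ is present in an extension, with $\bar\beta_i$ on the cliques $\beta_i$.*

*Proof.* **The system.** Build an upper unitriangular $k\times k$ matrix $T$ with two diagonal blocks. The first block has first index $s_1$ and last index $t_1$. For each monomial $\gamma\beta_{i_1}\cdots\beta_{i_r}$ of $a$, it has a separate increasing path from $s_1$ to $t_1$. The inner indices $z$ of this path carry labels $b_z=\beta_{i_1},\dots,\beta_{i_r}$, and the entries along it multiply to $(-1)^{r+1}\gamma$.

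The second block, from $s_2$ to $t_2$, does the same for the reversed polynomial. At the four end indices, put $b_z=0$ and $b_z^\perp=1$.

Let $P_z=e_ze_z^TT$ and $P'_z=T^{-1}e_ze_z^T$. For $z<y$ we have $P_z\to P_y$ and $P'_z\to P'_y$. For $z\ne y$ we have $P_z\perp P'_y$.

Take the product of $\mathrm{Mat}_k$ with the system whose contexts are $\{\beta_i,\beta_i^\perp\}$. Put $E_z=(b_z,P_z)$, read as $0$ at the end indices, and $E'_z=(b_z^\perp,P'_z)$. Add a context $\{F,F'\}$ with $F\perp E'_z$ and $F'\perp E_z$ for all $z$.

**The identities.** Put
$$\Pi=(1-E_1)\cdots(1-E_k),\qquad\Pi'=(1-E'_1)\cdots(1-E'_k),\qquad Q=\Pi+\Pi'-1.$$
By Lemma 4, after multiplying by $h_+(1)$ we may compute with $k\times k$ matrices over the algebra of the $\beta_i$. There $E_zQ=E'_zQ=0$. So the rows of $Q$ satisfy $Q_z=-b_z\sum_{y>z}T_{zy}Q_y$, and descending induction gives $h_+(1)Q=0$.

Since $FQ=QF=\Pi-F'$, it follows that
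$$h_+(1)F=Fh_+(1)=h_+(1)(1-\Pi).$$

Let $p=P_{s_1}+P_{t_2}$ and $p'=P_{t_1}+P_{s_2}$, and put $W_i=e_{s_i}e_{t_i}^T$. Expanding $\Pi$ as a sum over paths gives
$$h_+(1)\,pFp'=a(\beta)\,h_+(W_1),\qquad h_+(1)\,p'Fp=a^{\rm rev}(\beta)\,h_+(W_2).$$
Apply the second formula in the opposite algebra, where $h_-$ is a homomorphism. Together with the first, it gives
$$pFp'=a(\beta)\big(h_+(W_1)+h_-(W_2)\big).$$

The idempotent $\varepsilon=(e_{t_1}+e_{t_2})(e_{s_1}+e_{s_2}+e_{t_1})^T$ satisfies $\varepsilon W_i\varepsilon=\varepsilon$. Put $\bar\beta_i=(\beta_i,\varepsilon)$. Then $\varepsilon pFp'\varepsilon=a(\beta)\varepsilon=a(\bar\beta)$. The ideal statement follows because $\varepsilon$ generates $M_k(\mathbb Q)$ as an ideal. Let $\mathrm{Name}_a$ be a finite subsystem in which both statements hold.

**The extension.** Let $H_k$ be a gadget containing all pieces needed. The product system is realized in $X\otimes H_k$. Add two adjacent vertices $F,F'$. Join $F$ to the cliques $E'_z$ and $F'$ to the cliques $E_z$. Call the result $X_0$.

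Blow up $F$ and $F'$ to cliques indexed by $\{(x,z):x\in b_z\}$ and $\{(x,z):x\in b_z^\perp\}$, respectively. These have total size $k\,\omega(X)$. Call the resulting graph $X'=X_0[\mu]$.

Form a clocked graph $\widetilde X$ from twins of the vertices of $X$. Each vertex has one twin for every idempotent in $H_k$, with clock $0$, and one for each $P_z$ and each $P'_z$, with clock $z$. The vertices of $X'$ are naturally vertices of $\widetilde X$.

This gives a homomorphism $X_0^{\otimes n}[\mu^{\otimes n}]\to\widetilde X^{(n)}$. Over adjacent words of $X_0^{\otimes n}$, some coordinate has adjacent vertices of $X$ or orthogonal idempotents. Over a single word, two distinct lifts either differ within one clique $b_z$ or $b_z^\perp$, or are adjacent by the clock.

Lemma 3 and Theorem 6 give $f(X')\le k\,\omega(X)$. So $X'$ is tight and realizes $\mathrm{Name}_a$. It extends $X$ by $x\mapsto(x,\varepsilon)$, with $K_r$ given by a maximum clique times the pieces of $I-\varepsilon$. ∎

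The next lemma replaces any witness for a product of three events by a fixed one.

**Lemma 10** (recording). *There is a fixed witness $\mathrm{Rec}$ for $\beta_3\beta_2\beta_1$ with the following property. Fix any witness $B$ for this monomial. With finitely many gadgets, if $B$ is present in a tight graph $X$, then $\mathrm{Rec}$ is present in an extension, on the same three cliques.*

*Proof.* **The system.** Let $\Delta=e_{21}+e_{32}$, with indices in $\{1,2,3\}$. For $g,g'\in\{0,1\}$ and $y,z\in\{1,2,3\}$, define a matrix with indices in $\{0,1,2\}$ by
$$\Lambda_{g'y,gz}=\operatorname{diag}\Big(1,\ \big(I+(g'-g)\Delta\big)_{yz},\ \big(I-(g'-g)\Delta^T\big)_{yz}\Big).$$
The events are $b_z^\perp$ and $(g,z,p)$ for $p\in\mathrm{Mat}_3$, where $(0,z,e_{00})=(1,z,e_{00})=:b_z$. Declare:

- $(g,z,p)\perp(g',y,p')$ if $p'\Lambda_{g'y,gz}\,p=0$ and $p\,\Lambda_{gz,g'y}\,p'=0$;
- $b_z^\perp\perp(g,y,p)$ if $y=z$ or $p\perp e_{00}$.

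Write $A^k_{gz}=(g,z,e_{kk})$ for $k=1,2$. Make each $(g,z)$ a window, completed by $b_z^\perp$ and the $A^k_{gy}$ with $y\ne z$. Comparing contexts gives
$$\sum_{y,k}A^k_{0y}=\sum_{y,k}A^k_{1y}.\tag{9}$$

**The identity.** Put $n_1=e_{10}$ and $n_2=e_{02}$. Fix $k\in\{1,2\}$ and omit it from the notation. Let $\nu_{gz}$ be the image of $n_k$ in window $(g,z)$ under Lemma 4. Then $\nu=b\nu+\nu b=A\nu+\nu A$ in each window, so we may define $J_{gz}=\nu_{gz}b_z=A_{gz}\nu_{gz}$.

Let $\gamma=(I+(g'-g)\Delta)_{yz}$. The events $(g,z,e_{00}+n_k)$ and $(g',y,e_{kk}-\gamma n_k)$ are orthogonal, so $(A_{g'y}-\gamma\nu_{g'y})(b_z+\nu_{gz})=0$. Multiply by $A_{g'y}$ on the left and $b_z$ on the right. Every $A$ is orthogonal to every $b$, so
$$A_{g'y}J_{gz}=\gamma\,J_{g'y}b_z.$$
Events $A^1$ and $A^2$ are always orthogonal. Using (9), and then the last identity twice,
$$0=A_{03}J_{01}=\sum_yA_{03}A_{1y}J_{01}=\sum_y(I-\Delta)_{3y}(I+\Delta)_{y1}\,J_{03}b_yb_1=-J_{03}b_2b_1.$$
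This holds for both values of $k$. In window $(0,3)$ we have $b_3=h_+(e_{01})J^1_{03}+h_-(e_{20})J^2_{03}$. Hence $b_3b_2b_1=0$. Let $\mathrm{Rec}$ be a finite subsystem in which this holds.

**The extension.** Now let $b_1,b_2,b_3$ be the distinguished events of $B^+$. Take slots $(g,z,v\varphi)$ with label $b_z$, where $v\varphi$ ranges over a gadget containing the pieces needed for $\mathrm{Rec}$. Set
$$N\big((g',y,v'\varphi'),(g,z,v\varphi)\big)=\varphi'\Lambda_{g'y,gz}\,v.$$
Add a slot $*$ with label $1$, whose entries are computed using $v=e_0$ and $\varphi=e_0^T$.

Coordinate $0$ contributes to $\widehat N$ a matrix that factors through the label $1$. Put $\widehat I=\operatorname{diag}(b_z)$ and $\widehat\Delta=(\Delta_{yz}b_yb_z)$. Since $b_3b_2b_1=0$, we have $\widehat\Delta^2=0$, and so
$$\widehat I+(g'-g)\widehat\Delta=(\widehat I+g'\widehat\Delta)\,\widehat I\,(\widehat I-g\widehat\Delta).$$
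Thus coordinate $1$ factors through $b_1,b_2,b_3$. So does coordinate $2$, because reversal gives $b_1b_2b_3=0$.

Lemma 8 gives a graph $Y$ with $f(Y)\le\omega(X)+2\sum|b_z|$. The slots $*$ and $(0,z,e_{kk})$, $k=1,2$, exhibit $X\oplus K_{2\sum|b_z|}$ inside $Y$. So $Y$ is an extension of $X$.

Realize $b_z$ and $b_z^\perp$ on the slot $*$. Realize every other event $(g,z,p)$ as $b_z$ times the slots of the pieces of $p$. The declared orthogonalities hold, and each context has size $\omega(Y)$. ∎

**Proposition 11.** *For each polynomial $a$ there is a fixed witness $W_a$ with the following property. Fix any witness $B$ for $a$. With finitely many gadgets, if $B$ is present in a tight graph, then $W_a$ is present in an extension, on the same distinguished cliques.*

*Proof.* Let $W_a$ be the gluing of $\mathrm{Name}_a$ and $\mathrm{Rec}$ along $(p,F,p')=(b_3,b_2,b_1)$. There $a(\bar\beta)=\varepsilon pFp'\varepsilon=0$.

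Given $B$, apply Lemma 9 to its distinguished cliques. The gluing of $B$ and $\mathrm{Name}_a$ is a witness for $pFp'=0$, and it depends only on $B$ and $a$. Apply Lemma 10 to it. ∎

## 6. Proofs of the main theorems

**Proof of Theorem 2(b).** We first show that, with finitely many gadgets, no tight graph $X$ has $2\iota=0$ in $\mathcal R(X)$.

Suppose $X$ is such a graph. By completeness of equational logic, $\iota+\iota=0$ has a finite derivation. Its terms are built from extendable cliques by $+,-,\cdot$, with the empty clique serving as $0$. Each line is a defining relation, an instance of one of finitely many ring axioms, or a consequence of at most two earlier lines by an equality rule.

Give each subterm $t$ a name $\langle t\rangle$ of the form $\varepsilon pFp'\varepsilon$, made from four extendable cliques. For a generator, use that clique four times. For $t=t_1\circ t_2$, apply Lemma 9 to the polynomial $\langle t_1\rangle\circ\langle t_2\rangle$ in eight variables. Only three polynomials occur here. After finitely many extensions, every identity
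$$\langle t_1\circ t_2\rangle=\langle t_1\rangle\circ\langle t_2\rangle$$
has one of three fixed witnesses present.

The defining relations of $\mathcal R(X)$, and the vanishing of the empty clique, also have present witnesses from a fixed finite list. For example, the contexts $\{b,b',c\}$ and $\{b\cup b',c\}$ witness additivity.

Let $a_0$ be the difference of two names, a polynomial in eight variables. Call a line $s=t$ *stored* if $W_{a_0}$ is present on the cliques of $\langle s\rangle$ and $\langle t\rangle$.

We store the lines in order. For each line, $\langle s\rangle=\langle t\rangle$ follows from a bounded number of naming identities, defining relations and stored lines. For instance, an instance of distributivity needs five naming identities, however long its terms are. Gluing their witnesses gives a witness for $a_0$ from a finite list that is independent of $X$ and of the derivation. Proposition 11 stores the line. So one finite set of gadgets suffices for all lines of all derivations.

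After the last line, one more bounded gluing gives a realized system in which $2\iota=0$. Hence $\iota=0$ in its $\mathbb Q$-algebra. Apply Lemma 8 to a single slot labelled $\iota$, with the empty factorization. It gives $f(K_{\omega(X)})\le0$, a contradiction.

Let $H=H_1\oplus\dots\oplus H_r$ be the join of all the gadgets used. Then $G=\overline{X\oplus H}$. If $\Theta(G)=\alpha(G)$, then (1) gives a spectral point with
$$f(X)+\sum_jf(H_j)=\omega(X)+\sum_j\omega(H_j).$$
Since $f\ge\omega$, both $X$ and all the gadgets are tight. So $2\iota\ne0$ in $\mathcal R(X)$. ∎

**Proof of Theorem 2(a).** Put $\alpha=\alpha(G)=\omega(X)+\sum_j\omega(H_j)$. Take the direct sum of the given algebra and the complex matrix algebras of the gadgets. Weight their normalized traces by $\omega(X)/\alpha$ and $\omega(H_j)/\alpha$.

Taking tensor powers assigns to each vertex $u$ of $G^{\boxtimes k}$ an idempotent $E_u$ of trace $\alpha^{-k}$. These satisfy $E_uE_v=0$ for distinct nonadjacent $u,v$.

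A quantum independent set of size $t$ consists of projection matrices $\rho_i^u$, $i\in[t]$, with $\sum_u\rho_i^u=I$, and $\rho_i^u\rho_j^v=0$ whenever $i\ne j$ and $u,v$ are equal or adjacent [LP]. The matrices $Q_u=\sum_i\rho_i^u$ are projections, orthogonal on adjacent vertices.

So $\sum_uQ_u\otimes E_u$ is an idempotent of normalized trace $t\alpha^{-k}$. An idempotent in a C\*-algebra is similar to a projection, so $t\le\alpha^k$. Thus $\alpha\le\Theta(G)\le\Theta_q(G)\le\alpha$. ∎

**Proof of Theorem 1.** Consider a finite system of linear equations over $\mathbb F_2$, where equation $i$ has variable set $V_i$. Its *solution group* is generated by involutions $x_j$ and a central involution $J$. The variables in each $V_i$ commute, and each equation $\sum_j A_{ij}x_j=c_i$ becomes the relation $\prod_jx_j^{A_{ij}}=J^{c_i}$. Slofstra [Sl, §3] proved that it is undecidable whether $J=1$.

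Put $n=2^{\max|V_i|}$. A *multiplicity function* $\mu$ assigns a nonnegative integer to each pair $(i,a)$, where $a\in\mathbb F_2^{V_i}$ satisfies equation $i$, such that $\sum_a\mu(i,a)=n$ for every $i$. There are finitely many such functions.

Let $X_\mu$ be the following weighted version of the usual game graph. It has a clique $C_{i,a}$ of size $\mu(i,a)$ for each pair. Two such cliques are completely joined when their assignments disagree on a common variable. Put $G_\mu=\overline{X_\mu}\sqcup\overline H$. We claim that
$$J\ne1\iff\text{some }\mu\text{ has }\omega(X_\mu)=n\text{ and }\Theta(G_\mu)=\alpha(G_\mu),$$
and likewise with $\Theta_q$. This proves the theorem, since all the graphs $G_\mu$ can be listed and $\omega$ and $\alpha$ are computable.

Suppose $J\ne1$. Cut the group von Neumann algebra by the central projection $(1-J)/2$. Under the normalized trace, each group element has trace $0$ or $\pm1$. So the joint spectral projections
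$$\prod_{j\in V_i}\frac{1+(-1)^{a_j}x_j}{2}$$
have traces $\mu(i,a)/n$ for some multiplicity function $\mu$. After tensoring with $L^\infty[0,1]$, split each into $\mu(i,a)$ projections of trace $1/n$. Projections of adjacent vertices are orthogonal. Hence $\omega(X_\mu)=n$, and Theorem 2(a) applies.

Suppose $J=1$, and let $\mu$ satisfy $\omega(X_\mu)=n$. For $j\in V_i$, let $B_i^0,B_i^1\in\mathcal R(X_\mu)$ be the sums of the $C_{i,a}$ with $a_j=0$ and $a_j=1$, respectively. If also $j\in V_{i'}$, orthogonality gives $B_i^0=B_i^0B_{i'}^0=B_{i'}^0$.

So $x_j\mapsto B_i^0-B_i^1$ is well defined; variables in no equation are sent to $\iota$. Together with $J\mapsto-\iota$, this assignment respects all relations of the solution group. Since $J=1$, we get $2\iota=0$. Theorem 2(b) gives $\Theta_q(G_\mu)\ge\Theta(G_\mu)>\alpha(G_\mu)$. ∎
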